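\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Steady state sensitivity in the thermodynamic limit]{Steady state sensitivity analysis of driven lattice gases in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady-state sensitivity of the current in one-dimensional lattice gases with a conserved particle number. The spectral gap of these Markov chains vanishes with the system size, so perturbation theory applies only to perturbations that vanish with it. We remove this restriction. For every reversible finite-range exchange dynamics with positive rates, and every local perturbation of size $\eps$, the stationary current is $\eps F(\rho)+o(\eps)$. Here $F$ is the Green--Kubo coefficient, and the error is uniform in the density and in the size of all large systems. Differentiation therefore commutes with the thermodynamic limit. We use no gradient condition, no monotonicity and no knowledge of the perturbed steady state. We also show that for fixed small $\eps$ the Euler-scale evolution follows the Hamilton--Jacobi equation with flux $\eps F$, before and after shocks, up to an error $o(\eps)$ in the flux.
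\end{abstract}

\maketitle

\section{Introduction}

The steady-state sensitivity of a continuous time Markov chain (CTMC) is the derivative of a stationary expectation with respect to a parameter in the rates. It is usually computed by simulation, with finite differences or with likelihood ratio (LR) estimators. Wang and Plech\'a\v{c} \cite{WP}, building on Glynn and Olvera-Cravioto \cite{GO}, proved that LR estimators are asymptotically unbiased and that the centered ones have a variance bounded in time. Their theory concerns one fixed, geometrically ergodic chain.

In kinetic Monte Carlo lattice systems the simulated chain only stands in for a much larger one. Consider particles that hop on a ring of $N$ sites, and let $J_N(\eps)$ be the stationary current under a drive of strength $\eps$. An LR estimator returns $J_N'(0)$. A macroscopic sample under a small fixed drive is described by the opposite order of limits. The computation is meaningful only if
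\begin{equation}\label{eq:interchange}
\lim_{N\to\infty}\lim_{\eps\to0}\frac{J_N(\eps)}{\eps}
=\lim_{\eps\to0}\lim_{N\to\infty}\frac{J_N(\eps)}{\eps}.
\end{equation}
This identity underlies the Green--Kubo formula for the conductivity \cite{KLS,Spohn}, and it cannot be taken for granted. The relaxation time is of order $N^2$, and the driven steady state is in general unknown. With two conserved densities, an arbitrarily weak drive is known in the physics literature to separate a large ring into phases and to stop the current \cite{EKKM}.

Rigorous work on this question falls into three groups. The first assumes fast relaxation, uniformly in the volume \cite{CDR,CLMP,KO}, which excludes conservation laws. The second uses special structure. For gradient models the Gibbs measure remains stationary under a constant field \cite{KLS}, and attractive systems can be treated by coupling \cite{BGRS,Rez}. The third lets the drive vanish with the size. The nongradient method of Varadhan \cite{Var} was extended to lattice gases in \cite{FUY,VY} and made quantitative in \cite{FGW}. With it, Bertini, Faggionato and Gabrielli \cite{BFG} described the dynamics and the steady state for $\eps=O(1/N)$. This is the closest earlier result that we know for general rates. Compensated compactness reaches the shock regime for particular models with explicit steady states, but again needs an asymmetry that vanishes as a power of the scale \cite{FT}. We know of no earlier result that covers general rates with $\eps$ independent of $N$.

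\medskip

We consider three questions. First, does linear response hold uniformly in the system size? Second, does the same coefficient govern the large-scale evolution away from the steady state? Third, can a weak drive separate the system into phases?

Our main result, Theorem~\ref{thm:steady}, answers the first question for all one-dimensional finite-range lattice gases with positive rates, at every positive temperature. If $J_{N,k}$ is the stationary current with $k$ particles, then
\begin{equation}\label{eq:main}
\lim_{\substack{\eps\downarrow0\\ N\to\infty}}\ \max_{0\le k\le N}
\left|\frac{J_{N,k}(\eps)}{\eps}-F\Big(\frac kN\Big)\right|=0,
\end{equation}
with no relation between $\eps$ and $N$. The same bound holds for every spatially ergodic steady state of the infinite system. Theorem~\ref{thm:euler} answers the second question. Corollary~\ref{cor:phase} excludes phase separation when $F$ is, for instance, strictly concave.

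The usual entropy method controls the system at a typical place. It gives $J/\eps\approx\int F\,dm$, where $m$ is the unknown law of the local density, and it loses control of $m$ when $N\gg1/\eps$. We look instead at a place selected by an exponential weight on the integrated current. The law seen from there satisfies a local eigenvalue equation and an exact identity under shifts. The equation bounds its entropy production. The identity produces a diffusive flux of a definite sign, which acts as a maximum principle.

Several ingredients are borrowed. Exponential weights on the height function go back to G\"artner \cite{Ga}, and the tilted generator is standard for current fluctuations \cite{LS}. The boundary estimate in Section~\ref{sec:entropy} adapts the arguments of Holley and Stroock \cite{HS} and Fritz \cite{Fr}. The passage to viscosity solutions follows the pattern of Barles and Souganidis \cite{BS}. The classification of closed forms is quoted from Varadhan and Yau \cite{VY}.

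\medskip

Section~\ref{sec:framework} describes the model and collects preparatory results. Section~\ref{sec:entropy} introduces the tilted measures and bounds their entropy production, and Section~\ref{sec:limit} computes their current. Section~\ref{sec:euler} treats the Euler scale. Section~\ref{sec:steady} proves \eqref{eq:main} and discusses what it means for sensitivity estimators. Two lemmas are proved in the appendices.

\section{Mathematical framework}\label{sec:framework}

\subsection{The lattice gas and the sensitivity problem}
Let $\Z_N$ be the ring with $N$ sites and put $\Z_\infty=\Z$. A configuration is $\eta\in\{0,1\}^{\Z_N}$. Shifts act by $(\tau_x\eta)_y=\eta_{x+y}$ and $\tau_xG=G\circ\tau_x$. A function is \emph{local} if it depends on finitely many sites. The configuration $\eta^x$ is obtained by exchanging $\eta_x$ and $\eta_{x+1}$, and $\nabla_xG(\eta)=G(\eta^x)-G(\eta)$. We study the CTMC with generator
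\[
\cL_\eps G=\sum_x c^\eps_x\,\nabla_xG,\qquad c_x^\eps=\tau_xc^\eps,\qquad \eps\ge0,
\]
and write $c=c^0$ for the unperturbed rate.

\begin{assumption}\label{as:rates}
The rates $c^\eps$ are strictly positive and depend only on $\eta_{-R+1},\dots,\eta_R$, for a fixed $R$. As $\eps\downarrow0$ we have $c^\eps=c\,(1+\eps b+o(\eps))$ for some function $b$.
\end{assumption}

\begin{assumption}\label{as:balance}
There is a function $\Phi(\eta_1,\dots,\eta_R)$ such that $c_x(\eta)=c_x(\eta^x)e^{-\nabla_x\mathcal H(\eta)}$, where $\mathcal H=\sum_x\tau_x\Phi$.
\end{assumption}

Only the unperturbed dynamics is reversible. The function $b$ is arbitrary, and negative parameters are covered by changing the family $c^\eps$. Put
\[
v(\eta)=\eta_0-\eta_1,\qquad \beta(\eta)=b(\eta)-b(\eta^0).
\]
Thus $v$ is the charge carried to the right by an exchange across the bond $(0,1)$. Let $Q_t$ be the net charge that has crossed this bond by time $t$. On a finite ring with $k$ particles the chain is irreducible. We denote its steady state by $\pi^\eps_{N,k}$ and its current by
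\[
J_{N,k}(\eps)=\pi^\eps_{N,k}(c^\eps v).
\]

\begin{example}\label{ex:KLS}
The Katz--Lebowitz--Spohn model \cite{KLS} in a field $\eps$ has the Metropolis rates $c^\eps=\min\{1,\exp(-\nabla_0\mathcal H+\eps v)\}$, or the corresponding heat-bath rates. Both satisfy the assumptions for every finite-range $\mathcal H$, with $\beta=v$.
\end{example}

\subsection{The Green--Kubo coefficient}
For $0<\rho<1$ let $\nu_\rho$ be the Gibbs measure of $\mathcal H$ on $\Z$ whose chemical potential gives the density $\rho$. It is a stationary Markov chain of order $R$ with exponentially decaying correlations, and it depends smoothly on $\rho$. Let $\nu_0$ and $\nu_1$ be the point masses at the empty and the full configuration. With $\chi(\rho)=\sum_y\Cov_\rho(\eta_0,\eta_y)>0$ we have, for local $G$,
\[
\sum_y\Cov_\rho(\eta_y,G)=\chi(\rho)\,\widetilde G'(\rho),\qquad\text{where }\widetilde G(\rho)=\nu_\rho(G).
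\]

A \emph{form} is a family $\xi=(\xi_x)_{x\in\Z}$ of functions with $\xi_x(\eta^x)=-\xi_x(\eta)$. It is \emph{closed} if, almost surely, its sum vanishes along every finite sequence of exchanges that returns to the initial configuration. It is \emph{covariant} if $\xi_x=\tau_x\xi_0$, and then we identify it with $\xi_0$. For example, $v$ and $\beta$ are covariant forms. We give covariant forms the inner product
\[
\langle\xi,\xi'\rangle_\rho=\tfrac12\nu_\rho(c\,\xi_0\,\xi'_0).
\]
Let $\cE_\rho$ be the closure of the forms $\nabla\Gamma_g$, where $g$ is local and $\Gamma_g$ is the formal sum $\sum_y\tau_yg$. Let $w_\rho$ be the projection of $v$ on the orthogonal complement of $\cE_\rho$. Define
\begin{equation}\label{eq:GK}
\sigma(\rho)=\|w_\rho\|_\rho^2=\inf_g\|v+\nabla\Gamma_g\|_\rho^2,
\qquad F(\rho)=\langle\beta,w_\rho\rangle_\rho,
\end{equation}
and set $F=0$ outside $(0,1)$. The first formula is the variational form of the Green--Kubo conductivity \cite{Spohn}. In Example~\ref{ex:KLS} we have $F=\sigma$.

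\subsection{Preparatory results}
We quote three facts about the equilibrium dynamics. The mixing conditions in the cited works hold for every finite-range interaction in one dimension.

\begin{theorem}\label{thm:quoted}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(Georgii \cite{Ge}.)} A translation invariant probability measure on $\{0,1\}^\Z$ that is reversible for $\cL_0$ equals $\int\nu_r\,m(dr)$ for a probability measure $m$ on $[0,1]$.
\item[(b)] \textup{(Lu and Yau \cite{LY}; see also \cite{CM}.)} Let $\nu$ be the canonical Gibbs measure on an interval of $n$ sites, with any boundary condition and particle number. Then $\operatorname{Var}_\nu(G)\le Cn^2\sum_x\nu(c_x(\nabla_xG)^2)$, where the sum is over the bonds of the interval.
\item[(c)] \textup{(Varadhan and Yau \cite{VY}.)} For $0<\rho<1$, every closed covariant form in $L^2(\nu_\rho)$ belongs to $\R v+\cE_\rho$.
\end{enumerate}
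\end{theorem}

Part (b) also holds on a finite ring, because closing the interval changes the energy by a bounded amount.

We shall need to read off the coefficient of $v$ in part (c) from a spatial gradient. Fix a local function $G$ and put $U=\tau_1G-G$. Let $U_n$ be the conditional expectation of $U$ given the number of particles in $[-n,n]$ and the configuration outside. This function is the same for all $\nu_\rho$, and for the equilibrium on all rings with $N>2n+2R+1$.

\begin{lemma}\label{lem:canonical}
There are $C,\gamma>0$ and $n_0$, depending on $G$, such that $\|U_n\|_\infty\le Ce^{-\gamma n}$ for $n\ge n_0$.
\end{lemma}

The proof is in Appendix~\ref{app:canonical}. Take $n_0$ so large that $U$ depends only on $[-n_0,n_0]$. Put $\Delta_{n_0}=U-U_{n_0}$, and $\Delta_n=U_{n-1}-U_n$ for $n>n_0$. The function $\Delta_n$ depends on $[-n-R,n+R]$ and has mean zero under every canonical measure on $[-n,n]$. Hence there is a local function $g_n$, independent of $\rho$, with
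\begin{equation}\label{eq:poisson}
\sum_{-n\le x<n}c_x\nabla_xg_n=\Delta_n .
\end{equation}
For a form $\xi$ define
\begin{equation}\label{eq:R}
\cR^G_\rho(\xi)=-\frac12\sum_{n\ge n_0}\ \sum_{-n\le x<n}\nu_\rho(c_x\,\xi_x\,\nabla_xg_n).
\end{equation}
Let $v^\circ$ be the form that equals $v$ on the bond $x=0$ and vanishes on all other bonds.

\begin{lemma}\label{lem:R}
The $n$-th term of \eqref{eq:R} is bounded by $Cn^{3/2}e^{-\gamma n}\sup_x\|\xi_x\|_{L^2(\nu_\rho)}$, uniformly in $\rho$. Moreover,
\[
\cR^G_\rho=0\ \text{ on }\cE_\rho,\qquad
\cR_\rho^G(v)=\chi(\rho)\widetilde G'(\rho),\qquad
\cR^G_\rho(v^\circ)=\Cov_\rho(\eta_0,G).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:poisson} and Theorem~\ref{thm:quoted}(b), we have $\sum_x\nu_\rho(c_x(\nabla_xg_n)^2)\le Cn^2\|\Delta_n\|_\infty^2$. The bound follows from the Cauchy--Schwarz inequality and Lemma~\ref{lem:canonical}.

Suppose that $\xi_x=\nabla_xu$ for $-n\le x<n$. By reversibility, the partial sum of \eqref{eq:R} up to $n$ is $\nu_\rho(u\,(U-U_n))$. For the forms $\nabla\Gamma_g$, $v$ and $v^\circ$ we can take
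\[
u=\sum_{|y|\le2n}\tau_yg,\qquad u=\sum_{|y|\le n}y\,\eta_y,\qquad u=\sum_{1\le y\le n}\eta_y .
\]
These functions grow polynomially in $n$, so $\nu_\rho(uU_n)\to0$. Since $\nu_\rho(U)=0$, the three limits are
\[
\sum_y\Cov_\rho(\tau_yg,U),\qquad\sum_yy\Cov_\rho(\eta_y,U),\qquad\sum_{y\ge1}\Cov_\rho(\eta_y,U).
\]
Summation by parts gives the stated values. The first extends to $\cE_\rho$ by continuity.
\end{proof}

\begin{lemma}\label{lem:continuity}
The function $\sigma$ is positive and continuous on $(0,1)$, and $F$ is continuous on $\R$.
\end{lemma}

The proof is in Appendix~\ref{app:continuity}.

\section{Entropy production of tilted measures}\label{sec:entropy}

Fix $K\in\R$ and put $\theta=K\eps$. In this section and the next, constants may depend on $K$ but not on $\eps$ or $N$. We take $\eps$ small and $N\ge10R$. The generator tilted by the current through the bond $(0,1)$ is
\begin{equation}\label{eq:tilted}
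\cL^\theta G=\sum_x\hat c_x\nabla_xG+\theta j^\theta G,\qquad
\hat c_x=c^\eps_xe^{\theta v^\circ_x},\qquad
j^\theta=c^\eps\,\frac{e^{\theta v}-1}{\theta},
\end{equation}
with $j^0=c^\eps v$. We call a probability measure $\psi$ on $\{0,1\}^{\Z_N}$, $N\le\infty$, \emph{$K$-tilted with density $\rho$} if there is $\lambda\in\R$ such that, for all local $G$,
\begin{align}
\psi(\cL^\theta G)&=\lambda\,\psi(G),\label{eq:eigen}\\
\psi(G)&=\psi\big(e^{-\theta(\eta_1-\rho)}\tau_1G\big).\label{eq:shift}
\end{align}
For $K=0$ we also require $\psi(\eta_1)=\rho$. The steady state $\pi^\eps_{N,k}$ is $0$-tilted with density $k/N$. For $K\ne0$ such measures will appear in Section~\ref{sec:euler}. Taking $G=1$ gives
\begin{equation}\label{eq:basic}
\lambda=\theta\,\psi(j^\theta),\qquad\rho\in[0,1],\qquad\psi(\eta_1)=\rho+O(\eps).
\end{equation}

Let $B$ be an interval or the whole ring, and let $\psi_B$ be the marginal of $\psi$ on $B$. The bond $x$ is \emph{interior} to $B$ if $[x-R+1,x+R]\subset B$. For such a bond and $\zeta\in\{0,1\}^B$ we write
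\begin{equation}\label{eq:D}
p=c_x(\zeta)\psi_B(\zeta),\qquad p'=c_x(\zeta^x)\psi_B(\zeta^x),\qquad
D_x(B)=\sum_\zeta\big(\sqrt{p'}-\sqrt p\big)^2 .
\end{equation}
This is a squared Hellinger distance between marginals, so it increases with $B$. Let $B_n=[-n,n]$ if $2n+1<N$, and let $B_n$ be the whole ring otherwise.

\begin{theorem}\label{thm:entropy}
Every $K$-tilted measure satisfies $D_x(B_n)\le C\eps^2$ for all $n\le1/\eps$ and all bonds $x$ interior to $B_n$.
\end{theorem}

\begin{proof}
Let $I(n)$ be the sum of $D_x(B_n)$ over the interior bonds, for $n\ge R$. Put $M=\min\{N,\lceil1/\eps\rceil\}$.

\emph{Comparison of bonds.}
Iterating \eqref{eq:shift} gives $\psi(G)=\psi(g\,\tau_xG)$, where $g$ depends on the sites between $0$ and $x$. For $|x|\le2/\eps$ the function $\log g$ is bounded, and one exchange changes it by $O(\eps)$. Write $g'$ for the value of $g$ after the exchange. Then
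\[
\big(\sqrt{g'p'}-\sqrt{gp}\big)^2\le2g'\big(\sqrt{p'}-\sqrt p\big)^2+C\eps^2p .
\]
It follows that
\begin{equation}\label{eq:compare}
D_y(B)\le CD_{y+x}(B')+C\eps^2
\end{equation}
whenever $B'$ contains $B+x$ and the sites between $0$ and $x$. We take $y=0$ and average over $0\le x<M$:
\begin{equation}\label{eq:average}
D_0(B_n)\le\frac CM\,I(n+M)+C\eps^2 .
\end{equation}

\emph{The entropy balance.}
Let $\mu_n$ be the Gibbs probability measure of $\mathcal H$ on $\{0,1\}^{B_n}$, with free boundary, or periodic if $B_n$ is the ring. Put $f=\psi_{B_n}/\mu_n$. Equation \eqref{eq:eigen}, applied to indicators, shows that no exchange leads from the support of a marginal of $\psi$ to its complement. We may therefore use $G=\log f$ in \eqref{eq:eigen}, with any values where $f=0$. This gives
\begin{equation}\label{eq:balance}
\sum_x\psi(\hat c_x\nabla_x\log f)+\psi\big((\theta j^\theta-\lambda)\log f\big)=0 .
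\end{equation}
We bound the terms from above, using $\hat c_x=c_x(1+O(\eps))$.

For an interior bond, detailed balance gives $f(\zeta^x)/f(\zeta)=p'/p$. Since $\log y\le2(\sqrt y-1)$,
\[
\psi(\hat c_x\nabla_x\log f)\le2\sum_\zeta(1+O(\eps))\sqrt p\,\big(\sqrt{p'}-\sqrt p\big)
\le-\tfrac12D_x(B_n)+C\eps^2 .
\]

If $B_n$ is not the ring, a bounded number of other bonds contribute. Each is interior to $B_{n+R}$, and we compute $p$ and $p'$ in that set. Label each pair $\{\zeta,\zeta^x\}$ so that $y=f(\zeta)$ and $y'=f(\zeta^x)$ satisfy $y\le y'$. The contribution of the pair is at most
\[
C\big((p-p')_++\eps p\big)\log\frac{y'}y
\le C\Big(\big|\sqrt p-\sqrt{p'}\big|+\eps\sqrt p\Big)\sqrt p\,\log\frac{y'}y .
\]
We have $p\le C\mu_n(\zeta)y$, $\log(y'/y)\le2\sqrt{y'/y}$ and $\mu_n(\zeta)\le C\mu_n(\zeta^x)$. Hence $\sqrt p\log(y'/y)\le C\psi_{B_n}(\zeta^x)^{1/2}$. The sum of $\psi_{B_n}(\zeta^x)$ over $\zeta\in\{0,1\}^{B_{n+R}}$ is at most $4^R$. By the Cauchy--Schwarz inequality and the monotonicity of $D_x$, these bonds together contribute at most
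\[
C\eps+C\big(I(n+R)-I(n)\big)^{1/2}.
\]

For the last term of \eqref{eq:balance}, note that $\theta j^\theta=\theta cv+O(\eps^2)$. Also $\psi(\log^2f)\le C|B_n|^2$, because $f\le e^{C|B_n|}$ and $y\log^2y\le1$ for $y\le1$. Consider a pair $\{\zeta,\zeta^0\}$ with $p\ge p'$. As $v$ is antisymmetric, its contribution to $\psi(cv\log f)$ has absolute value at most
\[
\big|(p-p')\log f(\zeta)+p'\log(p/p')\big|
\le2\big|\sqrt p-\sqrt{p'}\big|\,\sqrt p\,\big(1+|\log f(\zeta)|\big).
\]
Thus $|\psi(cv\log f)|\le C|B_n|D_0(B_n)^{1/2}$. In the same way $|\psi(cv)|\le CD_0(B_n)^{1/2}$, and so $|\lambda|\le C\eps(D_0(B_n)^{1/2}+\eps)$. Inserting all these bounds in \eqref{eq:balance} yields
\begin{equation}\label{eq:I}
I(n)\le C\eps|B_n|\big(\eps+D_0(B_n)^{1/2}\big)
+C\,\mathbf 1_{\{2n+1<N\}}\Big(\eps+\big(I(n+R)-I(n)\big)^{1/2}\Big).
\end{equation}

\emph{Summation over windows.}
The sum $\mathcal I=\sum_{n\ge R}e^{-\eps n}I(n)$ is finite, since $I(n)\le Cn$. We have
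\[
\sum_ne^{-\eps n}|B_n|^i\le\frac{CM^i}\eps\quad(i=1,2),\qquad
\sum_{2n+1<N}e^{-\eps n}\le CM,
\]
and $\sum_ne^{-\eps n}(I(n+R)-I(n))\le C\eps\mathcal I$. By \eqref{eq:average},
\begin{equation}\label{eq:sumD}
\sum_{n\ge R}e^{-\eps n}D_0(B_n)\le C\mathcal I/M+C\eps .
\end{equation}
Multiply \eqref{eq:I} by $e^{-\eps n}$, sum, and apply the Cauchy--Schwarz inequality. The result is
\[
\mathcal I\le C\eps M+C(\eps M\mathcal I)^{1/2},
\]
so $\mathcal I\le C\eps M$. The left side of \eqref{eq:sumD} is then at most $C\eps$. As $D_0(B_n)$ increases with $n$, we get $D_0(B_n)\le C\eps^2$ for $n\le3/\eps$. The other bonds follow from \eqref{eq:compare}.
\end{proof}

\section{The limiting current of tilted measures}\label{sec:limit}

\begin{theorem}\label{thm:limit}
Fix $K$. Consider a sequence of $K$-tilted measures $\psi$ with $\eps\downarrow0$, with $N\to\infty$ (the value $\infty$ is allowed), and with densities converging to $\rho$. Along a subsequence, $\psi$ converges locally to $\bar\nu=\int\nu_r\,m(dr)$, where $m$ has mean $\rho$, and
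\begin{equation}\label{eq:limit}
\frac{\psi(j^\theta)}\eps\longrightarrow
\int F\,dm-K\int_0^1\frac{\sigma(r)}{\chi(r)}\,T(r)\,dr,
\qquad T(r)=\int_{(r,1]}(r'-\rho)\,m(dr')\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{The limiting measure and form.}
Let $\bar\nu$ be a local limit of $\psi$. It is translation invariant by \eqref{eq:shift} and reversible by Theorem~\ref{thm:entropy}. Theorem~\ref{thm:quoted}(a) gives its representation, and \eqref{eq:basic} shows that $m$ has mean $\rho$. This implies $T\ge0$.

For local $G$ we have $\psi(c_x\nabla_xG)=\sum_\zeta(p'-p)G(\zeta)$, in the notation \eqref{eq:D}. By Theorem~\ref{thm:entropy} and a diagonal argument, we may assume that $\eps^{-1}\psi(c_x\nabla_xG)$ converges for all $x$ and $G$. The limit is bounded by $C\|G\|_{L^2(\bar\nu)}$. Hence there is a form $\xi$, with $\sup_x\|\xi_x\|_{L^2(\bar\nu)}<\infty$, such that
\begin{equation}\label{eq:xi}
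\eps^{-1}\psi(c_x\nabla_xG)\longrightarrow\bar\nu(c_x\xi_xG)=-\tfrac12\bar\nu(c_x\xi_x\nabla_xG).
\end{equation}
Let $x$ be interior to $B_n$. On configurations of positive $\bar\nu$-probability, the conditional expectation of $\xi_x$ given the sites in $B_n$ is
\[
\lim\eps^{-1}(p'-p)/p=\lim\eps^{-1}\nabla_x\log(\psi_{B_n}/\mu_n).
\]
Its sum along a closed path of interior exchanges vanishes. Letting $n\to\infty$, martingale convergence shows that $\xi$ is closed.

Apply \eqref{eq:shift} to $c_x\nabla_xG$, divide by $\eps$ and pass to the limit. Reversibility gives $\bar\nu(Yc_y\nabla_yG)=-\frac12\bar\nu(c_y\nabla_yY\,\nabla_yG)$ for local $Y$, and we obtain
\[
\tau_1\xi_x=\xi_{x+1}-K\nabla_{x+1}\eta_1 .
\]
Since $\nabla_0\eta_1=v$ and $\nabla_1\eta_1=-\tau_1v$, the form
\[
\hat\xi=\xi-Kv^\circ
\]
is covariant. It is closed because $v^\circ$ is. The measures $\nu_r$ are mutually singular, so these properties hold under $\nu_r$ for $m$-almost every $r$. By Theorem~\ref{thm:quoted}(c),
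\begin{equation}\label{eq:slope}
\hat\xi\in a(r)\,v+\cE_r\qquad\text{for $m$-almost every }r\in(0,1).
\end{equation}
The coefficient is measurable in $r$, since $a(r)\chi(r)=\cR^{\eta_0}_r(\hat\xi)$ by Lemma~\ref{lem:R}. All forms vanish under $\nu_0$ and $\nu_1$.

\emph{The current.}
We divide \eqref{eq:eigen} by $\eps$ and pass to the limit. By Theorem~\ref{thm:entropy}, $\lambda=O(\eps^2)$. We expand
\[
\hat c_x=c_x\big(1+\eps\,\tau_xb+\theta v_x^\circ+o(\eps)\big)
\]
and use the two identities
\[
\bar\nu(c_x\,\tau_xb\,\nabla_xG)=\tfrac12\bar\nu(c_x\beta_x\nabla_xG),\qquad
\bar\nu(cvG)=-\tfrac12\bar\nu(cv\nabla_0G).
\]
Together with \eqref{eq:xi}, they give
\[
\sum_x\bar\nu\big(c_x(\beta_x-\hat\xi_x)\nabla_xG\big)=0\qquad\text{for all local }G .
\]
Replace $G$ by $G\,\varphi(\bar\eta_\ell)$, where $\varphi\in C^1$ and $\bar\eta_\ell$ is the density in $[-\ell,\ell]$. The new factor is affected by only two bonds, each by $O(1/\ell)$. Letting $\ell\to\infty$ gives
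\[
\int\varphi(r)\,\langle\beta-\hat\xi,\nabla\Gamma_G\rangle_r\,m(dr)=0 .
\]
Thus $\beta-\hat\xi$ is orthogonal to $\cE_r$ for almost every $r$. By \eqref{eq:GK} and \eqref{eq:slope},
\[
\langle\beta-\hat\xi,v\rangle_r=\langle\beta-\hat\xi,w_r\rangle_r=F(r)-a(r)\sigma(r).
\]
Now $j^\theta=c\nabla_0\eta_1+\eps cbv+\frac12\theta cv^2+o(\eps)$. Using \eqref{eq:xi} once more,
\begin{equation}\label{eq:current}
\frac{\psi(j^\theta)}\eps\longrightarrow\tfrac12\bar\nu\big(c(\beta-\xi_0+Kv)v\big)
=\int F\,dm-\int_{(0,1)}a\sigma\,dm .
\end{equation}

\emph{The response of a gradient.}
It remains to determine $a$. Fix a local $G$ and use the notation of Lemmas~\ref{lem:canonical} and~\ref{lem:R}. We claim that
\begin{equation}\label{eq:gradient}
\eps^{-1}\psi(\tau_1G-G)\longrightarrow\int\cR^G_r(\xi)\,m(dr).
\end{equation}
Let $n_1=\lfloor\min\{N/3,1/(2\eps)\}\rfloor$ and write $U=\sum_{n_0\le n\le n_1}\Delta_n+U_{n_1}$. For fixed $n$, \eqref{eq:poisson} and \eqref{eq:xi} show that $\eps^{-1}\psi(\Delta_n)$ converges to the $m$-integral of the $n$-th term of \eqref{eq:R}.

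To bound the tail, let $f=\psi_{B_{n+R}}/\mu_{n+R}$. Under each canonical measure $\nu$ on $[-n,n]$ the function $\Delta_n$ has mean zero. Therefore
\[
|\nu(f\Delta_n)|\le2\|\Delta_n\|_\infty\,\nu(f)^{1/2}\operatorname{Var}_\nu\big(\sqrt f\big)^{1/2}.
\]
Average over the particle number and the boundary condition. Theorems~\ref{thm:quoted}(b) and~\ref{thm:entropy} give
\[
|\psi(\Delta_n)|\le C\|\Delta_n\|_\infty\,n\Big(\sum_xD_x(B_{n+R})\Big)^{1/2}\le C\eps\,n^{3/2}e^{-\gamma n}.
\]

If $N/3\ge1/(2\eps)$, then $U_{n_1}=o(\eps)$ by Lemma~\ref{lem:canonical}. Otherwise Theorem~\ref{thm:entropy} applies to the whole ring. By translation invariance $U$, and hence $U_{n_1}$, has mean zero under every canonical measure of the ring. The preceding argument then gives $|\psi(U_{n_1})|\le C\eps N^{3/2}e^{-\gamma N/3}=o(\eps)$. This proves \eqref{eq:gradient}.

By Lemma~\ref{lem:R}, the right side of \eqref{eq:gradient} is
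\[
\int_{(0,1)}a\chi\widetilde G'\,dm+K\int\Cov_r(\eta_0,G)\,m(dr).
\]
By \eqref{eq:shift}, the left side converges to $K\bar\nu((\eta_0-\rho)G)$. The covariances cancel, and we find
\begin{equation}\label{eq:transport}
\int_{(0,1)}a\chi\,\widetilde G'\,dm=K\int(r-\rho)\,\widetilde G(r)\,m(dr).
\end{equation}
The function $a\chi\widetilde G'=\cR_r^G(\hat\xi)$ is $m$-integrable for each $G$.

\emph{Solving for the slope.}
Let $G_i$ be the indicator that the sites $1,\dots,R+i$ are empty. By the Markov property, $\widetilde G_i=\widetilde G_0\,q^i$, where $q(r)\in[0,1]$ is the probability that $R$ empty sites are followed by another one. For $0<r<1$ the transfer matrix gives $q=e^{-\Phi(0)-P}$, where $P$ is the pressure. Hence $q'=-rq/\chi<0$.

Thus \eqref{eq:transport} holds with $\widetilde G$ replaced by $\widetilde G_0\cdot\kappa(q)$, for every polynomial $\kappa$. The cases $i=0,1$ show that $a\chi\widetilde G_0'$ and $a\chi\widetilde G_0q'$ are integrable, so the identity extends to $\kappa\in C^1[0,1]$. Every $C^1$ function with compact support in $(0,1)$ has this form. Consequently the measures $a\chi\,m$ and $KT(r)\,dr$ have the same distributional derivative on $(0,1)$. They have the same total mass, by \eqref{eq:transport} with $G=\eta_0$. They are therefore equal, and \eqref{eq:current} becomes \eqref{eq:limit}.
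\end{proof}

The last term of \eqref{eq:limit} has the sign of $-K$. For large $|K|$ it outweighs any gain from spreading $m$.

\begin{corollary}\label{cor:maximum}
For every $\delta>0$ there are $K_0,\eps_0>0$ and $N_0<\infty$ with the following property. If $0<\eps<\eps_0$ and $N_0\le N\le\infty$, then every $K$-tilted measure with density $\rho$ satisfies
\[
\psi(j^\theta)\le\eps\,(F(\rho)+\delta)\quad\text{if }K=K_0,\qquad
\psi(j^\theta)\ge\eps\,(F(\rho)-\delta)\quad\text{if }K=-K_0 .
\]
\end{corollary}

\begin{proof}
Put $\Theta(\rho,r)=(r-\rho)\int_\rho^r\min\{\sigma/\chi,1\}$. By Lemma~\ref{lem:continuity}, $\Theta$ is continuous on $[0,1]^2$ and positive off the diagonal. Since $F$ is uniformly continuous, we can choose $K_0$ so that
\[
|F(r)-F(\rho)|\le\delta/2+K_0\,\Theta(\rho,r)\qquad\text{for all }\rho,r\in[0,1].
\]
As $m$ has mean $\rho$, we also have $T(r)=\int_{[0,r]}(\rho-r')\,m(dr')$. Use this expression for $r<\rho$ and the original one for $r\ge\rho$. Tonelli's theorem gives
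\[
\int_0^1\frac\sigma\chi\,T\,dr\ge\int\Theta(\rho,r)\,m(dr).
\]
The limit in \eqref{eq:limit} is therefore at most $F(\rho)+\delta/2$ for $K=K_0$, and at least $F(\rho)-\delta/2$ for $K=-K_0$. If no $\eps_0$ and $N_0$ existed, a sequence of counterexamples would contradict Theorem~\ref{thm:limit}.
\end{proof}

\section{Response on the Euler scale}\label{sec:euler}

We extend configurations on a ring periodically to $\Z$. The \emph{height function} is defined by
\[
h_t(0)=Q_t,\qquad h_t(x+1)-h_t(x)=-\eta_{x+1}(t).
\]
It records the integrated current through every bond. Consider the equation
\begin{equation}\label{eq:HJ}
\partial_tu=F(-\partial_xu),\qquad u(0,\cdot)=u_0,
\end{equation}
which is the integrated form of $\partial_t\rho+\partial_xF(\rho)=0$. Since $F$ is bounded and uniformly continuous, \eqref{eq:HJ} has a unique Lipschitz viscosity solution for Lipschitz data. Moreover, a Lipschitz subsolution stays below a Lipschitz supersolution if it does so initially \cite{CL}.

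\begin{theorem}\label{thm:euler}
For every $\delta>0$ there are $\eps_0>0$ and $N_0<\infty$ such that the following holds for each fixed $0<\eps<\eps_0$. For $L=1,2,\dots$ run the process on $\Z_{N_L}$, where $N_0\le N_L\le\infty$, from a deterministic configuration. Suppose that $L^{-1}h_0(\lfloor Lx\rfloor)\to u_0(x)$ for every $x\in\R$, and let $u$ be the viscosity solution of \eqref{eq:HJ}. Then, for all $t>0$ and $x\in\R$,
\[
\limsup_{L\to\infty}\frac1L\log\mathbb P\Big(\big|L^{-1}h_{Lt/\eps}(\lfloor Lx\rfloor)-u(t,x)\big|>\delta t\Big)<0 .
\]
\end{theorem}

\begin{proof}
Take $K_0$, $\eps_0$ and $N_0$ from Corollary~\ref{cor:maximum} with $\delta/2$ in place of $\delta$. Let $\theta=K_0\eps$. By \eqref{eq:tilted}, for local $G$ and $y\in\Z$,
\begin{equation}\label{eq:FK}
\frac d{ds}\E\big[e^{\theta h_s(y)}\tau_yG(\eta(s))\big]
=\E\big[e^{\theta h_s(y)}\tau_y(\cL^\theta G)(\eta(s))\big].
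\end{equation}
Define
\[
u_L(t,x)=\frac1{\theta L}\log\E\,e^{\theta h_{Lt/\eps}(Lx)}
\]
for $x\in L^{-1}\Z$, and interpolate linearly in $x$. These functions are $1$-Lipschitz in $x$. By \eqref{eq:FK} with $G=1$, they are $C/\eps$-Lipschitz in $t$. Take any subsequence along which $u_L$ converges locally uniformly to a limit $\bar u$, and along which $N_L$ is constant or tends to infinity. Then $\bar u(0,\cdot)=u_0$. We show that, in the viscosity sense,
\begin{equation}\label{eq:sub}
\partial_t\bar u\le F(-\partial_x\bar u)+\delta/2 .
\end{equation}

Let $\varphi$ be smooth, and let $\bar u-\varphi$ have a strict local maximum at $z_0=(t_0,x_0)$, with $t_0>0$. Choose a smooth cutoff $0\le\omega\le1$ that equals $1$ near $z_0$. Take its support in $\{t>0\}$, and so small that $\bar u-\varphi$ is maximal on it only at $z_0$. With $z=(\eps s/L,\,y/L)$, define a probability measure by
\[
\psi_L(G)=\frac1{Z_L}\sum_{y\in\Z}\int_0^\infty\omega(z)\,e^{-\theta L\varphi(z)}\,
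\E\big[e^{\theta h_s(y)}\tau_yG(\eta(s))\big]\,ds ,
\]
where $Z_L$ is the normalizing constant. The weight of the point $z$ is $\omega\,e^{\theta L(u_L-\varphi)}$. Hence the part of the support of $\omega$ outside any neighborhood of $z_0$ contributes an exponentially small fraction of $Z_L$, even if the factor $\omega$ is dropped.

Let $\psi$ be a local limit of $\psi_L$. It is a measure on a fixed ring with at least $N_0$ sites, or on $\Z$. Integrating \eqref{eq:FK} by parts in $s$ gives \eqref{eq:eigen}, with $\lambda=\theta\eps\,\partial_t\varphi(z_0)$. Next replace $y$ by $y+1$ in the sum. This multiplies $e^{\theta h_s(y)}$ by $e^{-\theta\eta_{y+1}(s)}$. Near $z_0$, it multiplies $e^{-\theta L\varphi}$ by a factor close to $e^{-\theta\partial_x\varphi(z_0)}$. In the limit we obtain \eqref{eq:shift}, with $\rho=-\partial_x\varphi(z_0)$.

Thus $\psi$ is $K_0$-tilted, and $\psi(j^\theta)=\eps\,\partial_t\varphi(z_0)$ by \eqref{eq:basic}. Corollary~\ref{cor:maximum} proves \eqref{eq:sub}.

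By comparison, $\bar u\le u+\delta t/2$. Since the subsequence was arbitrary, $\limsup_Lu_L\le u+\delta t/2$. Markov's inequality now gives
\[
\mathbb P\Big(L^{-1}h_{Lt/\eps}(\lfloor Lx\rfloor)>u(t,x)+\delta t\Big)\le e^{-\theta L(\delta t/2-o(1))}.
\]
For the lower deviation take $\theta=-K_0\eps$. The weights then concentrate at strict local minima of $\bar u-\varphi$. The second inequality of Corollary~\ref{cor:maximum} gives $\partial_t\bar u\ge F(-\partial_x\bar u)-\delta/2$, and the rest of the argument is unchanged.
\end{proof}

\begin{remark}
The limit $L\to\infty$ is taken at fixed $\eps$. No regularity of $u$ and no convexity of $F$ is assumed. The theorem is not an exact hydrodynamic limit at fixed $\eps$, because an error $\delta t$ remains. That error can be made arbitrarily small by decreasing $\eps$.
\end{remark}

\section{Steady state sensitivity}\label{sec:steady}

\subsection{Uniform linear response}

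\begin{theorem}\label{thm:steady}
For every $\delta>0$ there are $\eps_0>0$ and $N_0<\infty$ such that the following holds for all $0<\eps<\eps_0$.
\begin{enumerate}
\item[(a)] For all finite $N\ge N_0$ and all $0\le k\le N$,
\[
\big|J_{N,k}(\eps)-\eps F(k/N)\big|\le\delta\eps .
\]
\item[(b)] Let $\pi$ be a stationary measure of $\cL_\eps$ on $\Z$ that is translation invariant and ergodic under translations, with density $\rho$. Then $|\pi(c^\eps v)-\eps F(\rho)|\le\delta\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
Start the process from the steady state in question, and put $\rho=k/N$ in case (a). For almost every initial configuration, the hypothesis of Theorem~\ref{thm:euler} holds with $N_L=N$ and $u_0(x)=-\rho x$. The solution of \eqref{eq:HJ} is $u(t,x)=-\rho x+F(\rho)t$. Taking $(t,x)=(1,0)$, we get
\[
\mathbb P\big(|L^{-1}Q_{L/\eps}-F(\rho)|>\delta\big)\longrightarrow0 .
\]
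The variables $L^{-1}Q_{L/\eps}$ are bounded in $L^2$, since the rates are bounded. Their mean is the stationary current divided by $\eps$. Both claims follow.
\end{proof}

Part (a) is \eqref{eq:main}. It gives the following precise form of \eqref{eq:interchange}.

\begin{corollary}\label{cor:interchange}
If $k_N/N\to\rho$, then
\[
\lim_{N\to\infty}\frac{\partial J_{N,k_N}}{\partial\eps}(0+)=F(\rho),\qquad
\lim_{\eps\downarrow0}\limsup_{N\to\infty}\Big|\frac{J_{N,k_N}(\eps)}\eps-F(\rho)\Big|=0 .
\]
\end{corollary}

\begin{proof}
The steady state of a finite irreducible chain is a smooth function of its rates, so the derivative exists. Also $J_{N,k}(0)=0$ by reversibility. Now take the two iterated limits in Theorem~\ref{thm:steady}(a) and use the continuity of $F$.
\end{proof}

\begin{corollary}\label{cor:phase}
Suppose that there is an affine function $\ell$ such that $F-\ell$ vanishes at $\rho$ and has one strict sign on $[0,1]\setminus\{\rho\}$. This holds for every $\rho\in(0,1)$ if $F$ is strictly concave on $[0,1]$. Then $\pi^\eps_{N,k}$ converges locally to $\nu_\rho$ as $\eps\downarrow0$, $N\to\infty$ and $k/N\to\rho$, at arbitrary relative speeds.
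\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:limit} with $K=0$. Along a subsequence, the steady state converges to $\int\nu_r\,m(dr)$, where $m$ has mean $\rho$, and $J_{N,k}(\eps)/\eps\to\int F\,dm$. By Theorem~\ref{thm:steady} this limit is $F(\rho)$. Hence $\int(F-\ell)\,dm=0$, and $m$ is the point mass at $\rho$.
\end{proof}

\subsection{Sensitivity estimators and a benchmark}
On a fixed ring, the LR estimators of \cite{WP} have the finite-volume derivative as their long-time mean, once the explicit $\eps$-dependence of the observable $c^\eps v$ is added. Corollary~\ref{cor:interchange} shows that this derivative converges to the response of the macroscopic system.

The results also justify the finite difference estimator $Q_t/(\eps t)$, which uses one trajectory of the driven chain. By Theorem~\ref{thm:euler}, it lies within $\delta$ of $F(\rho)$ with probability tending to one as $t\to\infty$. This holds on every large ring and on $\Z$, from every initial configuration of density $\rho$. The step $\eps$ can be chosen independently of the system size.

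\begin{example}
Let $\Phi=0$ and $c=1$, so that the unperturbed chain is the symmetric simple exclusion process. The sum $\sum_x\tau_xv$ telescopes, so $v$ is orthogonal to $\cE_\rho$. Hence $w_\rho=v$ and $F(\rho)=\nu_\rho(bv)$, where $\nu_\rho$ is the Bernoulli measure. For the perturbation $b=\eta_{-1}\eta_0(1-\eta_1)\eta_2$ we obtain
\[
J_{N,k}(\eps)=\eps\big(\rho^3(1-\rho)+o(1)\big),\qquad\rho=k/N,
\]
as $\eps\downarrow0$ and $N\to\infty$. This flux is neither convex nor concave. The entropy method alone would only place $J/\eps$ between its convex and concave envelopes.
\end{example}

\begin{remark}
The height function requires one space dimension and one conserved quantity. We do not prove \eqref{eq:interchange} in higher dimensions, where the argument does not exclude stripes parallel to the drive. The proof also uses compactness, and so gives no rate for the error in \eqref{eq:main}.
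\end{remark}

\appendix

\section{Translation invariance of canonical measures}\label{app:canonical}

\begin{proof}[Proof of Lemma~\ref{lem:canonical}]
We use a path-switching bijection. Suppose that $G$ depends on the sites in $[-k,k]$, and put $\ell=n-k-1$. Fix a canonical measure on $[-n,n]$. Read the configuration on $[-k-\ell,\,k+\ell+1]$ as a word $XWY$, where $W$ has $2k+1$ letters. In the first reading the lengths of $(X,Y)$ are $(\ell,\ell+1)$, and $G$ is a function of $W$. In the second they are $(\ell+1,\ell)$, and $\tau_1G$ is the same function of $W$.

Call a reading \emph{good} if two conditions hold. Within their first $\ell/3$ letters, $X$ and $Y$ contain the same $R$-letter word at the same distance from their left ends. Within their last $\ell/3$ letters, they contain the same $R$-letter word at the same distance from their right ends.

For a good reading, choose the two matches closest to the respective ends. Exchange the parts of $X$ and $Y$ that lie strictly between the matches. This swaps the lengths of $X$ and $Y$, and it preserves $W$ and the number of particles. It preserves the energy, because the exchanged parts are flanked by identical words of length $R$. The chosen matches are unchanged, so repeating the operation undoes it. We have thus a measure-preserving bijection between configurations that are good in the first reading and those that are good in the second. Their contributions to $U_n$ cancel.

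It remains to bound the probability that a reading is not good. Cut the first $\ell/3$ letters of $X$ and $Y$ into aligned blocks of length $2R$. Condition on all sites outside one pair of blocks. If the pair holds at most $2R$ particles, they can be arranged so that both blocks begin with $R$ zeros. Otherwise they can be arranged so that both begin with $R$ ones. The conditional probability of this arrangement is bounded below by a constant depending only on $\Phi$ and $R$. The number of disjoint pairs is proportional to $n$, so the probability of no match is at most $Ce^{-\gamma n}$. The right ends are treated in the same way.
\end{proof}

\section{Continuity of the response coefficient}\label{app:continuity}

\begin{proof}[Proof of Lemma~\ref{lem:continuity}]
Write $\cR_\rho=\cR_\rho^{\eta_0}$. Lemma~\ref{lem:R} gives $\chi(\rho)=\cR_\rho(w_\rho)\le C\|w_\rho\|_\rho$, so $\sigma>0$. By \eqref{eq:GK}, $\sigma$ is an infimum of continuous functions, and hence upper semicontinuous.

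For lower semicontinuity let $r_i\to\rho\in(0,1)$, with $\sigma(r_i)$ convergent. Along a subsequence, $\nu_{r_i}(w_{r_i}G)\to\nu_\rho(wG)$ for all local $G$, where $w$ is a covariant form with $\|w\|_\rho^2\le\lim\sigma(r_i)$. Each $w_{r_i}$ is closed. An exchange interior to $B_n$ does not alter the conditional law of the configuration outside $B_n$. The conditional expectations of $w_{r_i}$ given $B_n$ are therefore closed along interior bonds. They converge pointwise to those of $w$, so $w$ is closed.

The terms of \eqref{eq:R} involve local functions that do not depend on the density, and the series converges uniformly. Hence $\cR_\rho(w)=\lim\chi(r_i)=\chi(\rho)$. Theorem~\ref{thm:quoted}(c) and Lemma~\ref{lem:R} now give $w\in v+\cE_\rho$, so $\sigma(\rho)\le\|w\|_\rho^2$. Thus $\sigma$ is continuous on $(0,1)$.

For any local $g$ we have
\[
\|v+\nabla\Gamma_g-w_r\|_r^2=\|v+\nabla\Gamma_g\|_r^2-\sigma(r).
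\]
The right side is continuous in $r$, and a suitable $g$ makes it arbitrarily small at $r=\rho$. Near $\rho$, the function $F$ is then arbitrarily close to the continuous function $\langle\beta,v+\nabla\Gamma_g\rangle_r$. This proves continuity on $(0,1)$. Finally,
\[
|F(r)|\le\|\beta\|_r\|v\|_r\le C\,\nu_r(\eta_0\ne\eta_1),
\]
which tends to zero as $r$ tends to $0$ or $1$.
\end{proof}

\end{document}
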